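\documentclass{amsart}
\usepackage{amsmath,amssymb,esint,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Sp}{\mathbf{S}}
\newcommand{\D}{\mathbf{D}_\kappa}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Line defects with unequal elastic constants]{Finite length of line defects in liquid crystals with unequal elastic constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Alper proved that, in the one-constant approximation, the defect set of a minimizer of the modified Ericksen energy has locally finite length. We extend this theorem to unequal elastic constants near the one-constant values, where no monotonicity formula is known. Under a doubling bound at a single scale, the defect set is a $C^{1,\gamma}$ curve outside finitely many points, and its length and the number of these points are bounded a priori. When the coefficient $\kappa$ of $|\nabla s|^2$ is large, the doubling bound is automatic and the estimates do not depend on the minimizer. For arbitrary coercive Frank constants and large $\kappa$, the defect set has dimension at most $1+C\kappa^{-1/8}$.
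\end{abstract}

\maketitle

\section{Introduction}

\subsection{Defects of Minimizing Configurations}
Ericksen's model \cite{E} describes a nematic liquid crystal by a director $n$ and a degree of orientation $s$, whose zeros are the defects. For equal elastic constants, Lin \cite{Lin89,Lin91} identified minimizers with energy-minimizing maps into a cone and estimated the dimension of the defect set by means of Almgren's frequency. Hardt and Lin \cite{HL93} found that line defects appear once $n$ takes values in $\mathbf{RP}^2$. For this modified model, Alper, Hardt and Lin \cite{AHL} showed that the defect set is locally a finite union of points and H\"older curves. Alper \cite{A}, building on \cite{NV,DLMSV}, then proved that these curves have finite length.

These arguments need the monotonicity of the frequency, as does the work on the regularity of branch sets in related isotropic problems \cite{K,LPZ}. For unequal constants, existence and regularity of minimizers go back to Lin and Poon \cite{LP}, but \cite[Section 1.2]{A} lists even the dimension estimate as open. In the Oseen--Frank model, Almgren and Lieb \cite[Section 6.1]{AL} treated point singularities for nearly equal constants by compactness; see also \cite{BL}. For lines, compactness alone is not enough. It shows that a defect is nearly straight at each scale, which is also true of a Koch curve with a small angle.

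\subsection{The Modified Ericksen Energy}
For $\kappa>1$ let
\[
\Phi(n)=\Big(\sqrt{\kappa-\tfrac13},\ \tfrac1{\sqrt2}\big(n\otimes n-\tfrac13I\big)\Big)\in\R^6,\qquad \D=\{s\Phi(n): s\ge0,\ n\in\Sp^2\}.
\]
This cone over $\mathbf{RP}^2$ is isometric to the one in \cite{AHL,A}. If $u=s\Phi(n)$, then $|u|^2=\kappa s^2$ and $|\nabla u|^2=\kappa|\nabla s|^2+s^2|\nabla n|^2$. The energy density is
\begin{align*}
X&=s^2W+\kappa_5|\nabla s|^2+\kappa_6(n\cdot\nabla s)^2+\psi(s),\\
W&=\kappa_1(\operatorname{div}n)^2+\kappa_2(n\cdot\operatorname{curl}n)^2+\kappa_3|n\times\operatorname{curl}n|^2+(\kappa_2+\kappa_4)\big[\operatorname{tr}(\nabla n)^2-(\operatorname{div}n)^2\big].
\end{align*}
Here $\psi\in C^2[0,\infty)$, $\psi(0)=\psi'(0)=0$, and $\psi''$ is bounded. A \emph{minimizer} is a map $u\in H^1_{\rm loc}(\Omega;\D)$, $\Omega\subset\R^3$, that minimizes $\int X$ with respect to compactly supported changes.

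Potentials that tend to infinity at $s=1$ are covered for minimizers with $s\le s_0<1$. Indeed, truncating $s$ does not increase the elastic energy. So we may replace $\psi$, beyond a point $s_1\in(s_0,1)$ with $\psi'(s_1)>0$, by an increasing function with bounded second derivative.

We write $\M_\eps(\Omega)$ for the set of minimizers of all energies with
\[
|\kappa_1-1|,\ |\kappa_2-1|,\ |\kappa_3-1|,\ |\kappa_4|,\ |\kappa_5-\kappa|,\ |\kappa_6|,\ \sup|\psi''|\ \le\ \eps .
\]
Thus $\M_0$ consists of the minimizers of $\int|\nabla u|^2$, the case studied in \cite{A}. The rescaling $u\mapsto\lambda u(x+r\,\cdot)$ keeps the $\kappa_i$ and multiplies $\sup|\psi''|$ by $r^2$. The condition on $\psi$ therefore only restricts the scale.

\subsection{The Main Results}
Let $Z=Z(u)=u^{-1}\{0\}$ be the defect set.

\begin{theorem}\label{main}
Let $\kappa>1$, $0<\gamma<1$ and $\Lambda\ge1$. There are $\eps,c,C>0$, depending only on $\kappa,\gamma,\Lambda$, with the following property. If $u\in\M_\eps(B_5)$ and
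\begin{equation}\label{dbl}
0<\int_{B_5}s^2\le\Lambda\int_{B_1}s^2,
\end{equation}
then $u$ is continuous, and:
\begin{enumerate}[(i)]
\item $\mathcal H^1(Z\cap B_1)\le C$, and the $t$-neighborhood of $Z\cap B_1$ has volume at most $Ct^2$ for $0<t\le1$.
\item Outside a set of at most $C$ points, $Z\cap B_1$ is an embedded one-dimensional $C^{1,\gamma}$ manifold.
\item For $b\in Z\cap B_1$ and all small $r$, the set $Z\cap\overline{B_r(b)}\setminus\{b\}$ consists of an even number, at most $C$, of disjoint arcs joining $\partial B_r(b)$ to $b$. Parametrized by the distance $t$ from $b$, they are $\sqrt2$-Lipschitz and at least $ct$ apart.
\end{enumerate}
\end{theorem}

A nontrivial map in $\M_0$ satisfies \eqref{dbl} around each point with some $\Lambda$, so Theorem \ref{main} contains \cite[Theorems 1.1 and 1.2]{A}. For large $\kappa$, no hypothesis on the minimizer is needed.

\begin{theorem}\label{universal}
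There is an absolute constant $\kappa_*$ with the following property. For $\kappa\ge\kappa_*$ and $0<\gamma<1$ there are $\eps,c,C>0$, depending only on $\kappa,\gamma$, such that (i)--(iii) hold for every $u\in\M_\eps(B_{10})$ with $u\not\equiv0$.
\end{theorem}

By scaling, for an open set of elastic constants, every nontrivial minimizer in a connected domain has a locally rectifiable defect set. Moreover $\mathcal H^1(Z\cap B_r(x))\le Cr$ whenever $B_{10r}(x)\subset\Omega$ and $r^2\sup|\psi''|\le\eps$, whatever the boundary data. Far from the one-constant regime we obtain a dimension bound.

\begin{theorem}\label{dimension}
Suppose that
\begin{equation}\label{coercive}
k_0^{-1}|\nabla n|^2\le W\le k_0|\nabla n|^2,\qquad|\kappa_6|\le k_0,
\end{equation}
and that $\kappa_5=\kappa$ is sufficiently large in terms of $k_0$. For a nontrivial minimizer in a connected domain, the set $\{x:\liminf_{r\to0}\fint_{B_r(x)}s=0\}$ has Hausdorff dimension at most $1+C(k_0)\kappa^{-1/8}$.
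\end{theorem}

This set is $Z$ when $u$ is continuous. We leave two questions open: whether $\eps$ can be chosen independently of $\Lambda$ when $1<\kappa<\kappa_*$, and whether the length is finite in the full setting of Theorem \ref{dimension}. We do not compute $\eps$ or $\kappa_*$.

\subsection{The Strategy of the Proof}
Section \ref{sec:compact} treats the limit $\eps\to0$. In Section \ref{sec:gaps} we show that the degrees of homogeneous maps in $\M_0$ form a closed null set. We use Sard's theorem, a decay argument in the manner of \cite{AA}, and a finite-dimensional reduction in the manner of \cite{S83}. As the scale decreases, the doubling index of a map in $\M_\eps$ cannot rise through a gap in this set. For linear equations, where the degrees are integers, this substitute for monotonicity appears in \cite{LS,HJ}.

Section \ref{sec:reg} is the main step. For $\eps>0$ there is no explicit model of a line defect, so we compare $u$ with its own translates. We prove that $u(p+\cdot)$ is a Lipschitz function of the defect point $p$ in a weighted norm, by blowing up a seminorm as in \cite{S97}. The boundary condition for the linearized problem is a balance of forces, which needs only translation invariance.

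Section \ref{sec:univ} proves the doubling bound for large $\kappa$. Section \ref{sec:final} concludes by counting scales, following the idea of quantitative stratification \cite{CNV}.

\section{Compactness and the one-constant limit}\label{sec:compact}

Fix $\kappa$ and $\gamma$, put $\alpha=1/(2\sqrt\kappa)<1/2$, and choose
\[
0<\eta<\min\{\alpha/2,\ 1/2-\alpha,\ 1-\gamma\}.
\]
We use the notation
\[
f^y=f(y+\cdot),\qquad\|f\|_r=\Big(\fint_{B_r}|f|^2\Big)^{1/2},\qquad N_u(y,r)=\log_2\frac{\|u^y\|_{2r}}{\|u^y\|_r}\ge-\frac32 .
\]
We have $X=A(u)[\nabla u,\nabla u]+\psi(s)$, where $A$ is smooth and $0$-homogeneous on $\D\setminus\{0\}$. On the unit sphere, $A-I$ is $O(\eps)$ together with its derivatives.

Multiplying the nearest point projection by a $0$-homogeneous cutoff gives a $1$-homogeneous Lipschitz retraction $\Pi:\R^6\to\D$. It equals the projection in a conical neighborhood of $\D\setminus\{0\}$.

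\begin{lemma}\label{compact}
There are $\eps_0,\gamma_0>0$ such that for $u\in\M_{\eps_0}(B_1)$ and $t<1$,
\[
\|\nabla u\|_{L^2(B_t)}+\|u\|_{C^{0,\gamma_0}(B_t)}\le C(t)\|u\|_1 .
\]
If $u_j\in\M_{\eps_j}(\Omega)$ is bounded in $L^2_{\rm loc}$ and $\eps_j\to0$, then a subsequence converges locally uniformly to a map in $\M_0(\Omega)$.
\end{lemma}

\begin{proof}
The variation $(1+t\chi^2)u$ gives
\begin{equation}\label{cacc}
\int\chi^2|\nabla u|^2\le C\int(\chi^2+|\nabla\chi|^2)|u|^2 .
\end{equation}
We claim that every $g\in H^1(\Sp^2;\D)$ with $\int|\nabla g|^2=1$ extends to $B_1$ with Dirichlet energy at most a fixed $\vartheta<1$. Let $K$ be large. If $\int|g|^2\le K$, then $|x|^{1/K}g(x/|x|)$ has energy at most $(K+1)/(K+2)$.

Otherwise choose a value $p$ of $g$ with $\int|g-p|^2\le C$, so that $|p|^2\ge K/C$. The harmonic extension $h$ satisfies $\int|\nabla h|^2\le1/2$, $\|\nabla h\|_{L^3}\le C$ and $\int|h-p|^2\le C$. The map $\Pi$ is $1.1$-Lipschitz on a ball about $p$ of radius comparable to $|p|$, and $h$ leaves this ball on a set of measure at most $C/K$. Hence $\Pi\circ h$ has energy at most $0.61+CK^{-1/3}$. The claim follows.

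Let $D(r)=\int_{B_r(x)}|\nabla u|^2$. Compare $u$ with this extension, and use Poincar\'e's inequality to estimate the potential of the competitor. For small $\eps_0$ we get
\[
D(r)\le\vartheta' rD'(r)+Cr^2\|u\|^2_{L^6(B_r(x))}
\]
with $\vartheta'\in(1/2,1)$. Integrating gives $D(r)\le Cr^{1/\vartheta'}\|u\|_1^2$ in the interior, and Morrey's lemma applies.

Finally let $u_j\to u$, and let $v$ agree with $u$ outside a compact set. Among many disjoint thin collars around this set, choose one on which $u$ and a subsequence of the $u_j$ have small energy. Let $\chi$ pass from $1$ to $0$ across it. Comparing $u_j$ with $\Pi(\chi v+(1-\chi)u_j)$ shows that $v$ has no less energy than $u$.
\end{proof}

Away from $Z$, a map in $\M_{\eps_0}$ is a H\"older solution of an elliptic quasilinear system in a chart of $\D$, so it satisfies $C^{1,\gamma}$ estimates \cite[Chapter VI]{G}. Thus the convergence in Lemma \ref{compact} is $C^1$ away from the zeros of the limit.

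The difference of two solutions solves a linear elliptic system. Suppose that $u,\tilde u$ minimize the same energy in $B_r$, that $|u|$ and $|\tilde u|$ are comparable to a constant $m$, and that $\|u-\tilde u\|_r/m$ is small. Then
\begin{equation}\label{diff}
r|\nabla u|\le Cm,\qquad|u-\tilde u|+r|\nabla(u-\tilde u)|\le C\|u-\tilde u\|_r\quad\text{in }B_{r/2},
\end{equation}
and there is a corresponding $C^{1,\gamma}$ estimate. As $\eps\to0$, normalized differences converge to Jacobi fields of the Dirichlet energy.

Write $x=(x',x_3)$, $x'=re^{i\theta}$, and
\[
u_0(x)=\kappa^{-1/2}r^\alpha\,\Phi\big(\cos\tfrac\theta2,\sin\tfrac\theta2,0\big).
\]
The group $G=(0,\infty)\times SO(3)$ acts on $\D$ by dilations and rotations of $n$. A \emph{cylinder} is a map $g\,u_0\circ Q$ with $g\in G$ and $Q\in SO(3)$. Its zero set is its \emph{axis}. A loop around the axis is sent to a noncontractible loop in $\D\setminus\{0\}$, that is, $n$ is not orientable along it. We need the following known facts.

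\begin{lemma}\label{known}
Let $v\in\M_0$ be nontrivial in a connected domain.
\begin{enumerate}[(a)]
\item $N_v(x,r)$ is finite, nonnegative and nondecreasing in $r$. If $N_v(x,r/2)=N_v(x,r)=\beta$, then $v$ is $\beta$-homogeneous about $x$ in $B_{2r}(x)$.
\item If $v$ is nonconstant, homogeneous and invariant along a line, then it is a cylinder.
\item If $v$ is homogeneous and $v(p)=0$ with $p\ne0$, then every tangent map at $p$ is a cylinder with axis $\R p$. For general $v$, we have $N_v(x,0^+)\ge\alpha$ at each nonisolated zero.
\end{enumerate}
\end{lemma}

By \cite[Lemmas 2.2 and 2.3]{AHL}, the logarithm of $\fint_{\partial B_r(x)}|v|^2$ is finite, nondecreasing and convex in $\log r$, and it is affine only if $v$ is homogeneous. Part (a) follows from H\"older's inequality and its equality case. Part (b) is the classification of homogeneous minimizers of two variables, \cite[Lemma 3.1]{AHL} and \cite{HL93}. Part (c) follows from (a) and (b) by dimension reduction; see \cite[Remark 4.2]{A}.

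We next describe the Jacobi fields along $u_0$. The image of $u_0$ is a flat, totally geodesic subcone, in whose developing coordinate $u_0=(x_1+ix_2)^\alpha$. Its unit normal is parallel and changes sign around the axis. The sectional curvature of $\D$ is $(\kappa-1)/|u|^2$ on planes tangent to the link, and $0$ on radial planes. Hence a Jacobi field $J$ has a complex tangential part $f$ and a real normal part $g$, with
\[
\Delta f=0,\qquad\Delta g+(\tfrac14-\alpha^2)r^{-2}g=0.
\]
Expand $f=\sum_kf_ke^{i(k+\alpha)\theta}$ and $g=\sum_kg_ke^{i(k+1/2)\theta}$. Each coefficient $\varphi(r,x_3)$ solves
\begin{equation}\label{modes}
\varphi_{rr}+r^{-1}\varphi_r+\varphi_{33}=\mu^2r^{-2}\varphi,\qquad
\mu=\begin{cases}|k+\alpha|&\text{for }f_k,\\ \sqrt{k(k+1)+\alpha^2}&\text{for }g_k.\end{cases}
\end{equation}
There are three cases.
\begin{itemize}
\item $\mu=\alpha$ for $f_0$ and $g_0=\overline{g_{-1}}$. The solutions $r^\alpha$ span four real dimensions, and so form the tangent space of the orbit $Gu_0$.
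\item $\mu=1-\alpha$ for $f_{-1}$. The solutions $r^{\alpha-1}$ are the translations $c\cdot\nabla u_0$.
\item $\mu\ge1+\alpha$ for all other coefficients.
\end{itemize}
In particular, $\alpha$ is the only exponent $\pm\mu$ in $[\alpha-2\eta,\alpha+2\eta]$.

\section{Gaps in the set of frequencies}\label{sec:gaps}

Let $\mathcal S\subset[0,\infty)$ be the set of degrees of nontrivial homogeneous maps in $\M_0(\R^3)$.

\begin{proposition}\label{sard}
The set $\mathcal S$ is closed and has Lebesgue measure zero.
\end{proposition}

\begin{proof}
The homogeneous minimizers with $\|v\|_1=1$ and bounded degree form a compact set, so $\mathcal S$ is closed. Let $v_j\to v$ be such maps, with degrees $\beta_j\to\beta>0$, and let $w_j,w$ be their restrictions to $\Sp^2$. By compactness, it suffices to show that for large $j$ the $\beta_j$ lie in a null set that depends only on $v$.

\textbf{Step 1: the zeros.} By Lemma \ref{known}(c), the zeros of $w$ are isolated and $n$ is not orientable around them. So each zero $p$ is a limit of zeros $p_j$ of $w_j$. For $r\le r_0$,
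\[
\alpha\le N_{v_j}(p_j,r)\le N_{v_j}(p_j,r_0)\to N_v(p,r_0),
\]
and the last quantity tends to $\alpha$ as $r_0\to0$. Every limit of normalized blow-ups of $v_j$ at $p_j$, with radii tending to zero, is therefore $\alpha$-homogeneous. It is also invariant in the direction $p$, so it is a cylinder with axis $\R p$. In particular, $p_j$ is the only zero of $w_j$ in a fixed neighborhood of $p$.

\textbf{Step 2: uniform decay.} Take rotations $R_j\to I$ with $R_jp=p_j$. Let $\hat w_j(\ell,\theta)$, $\ell\ge\ell_0$, be $w_j\circ R_j$ in the stereographic coordinate $e^{-\ell+i\theta}$ centered at $p$. The part of
\[
\Delta\hat w_j+\beta_j(\beta_j+1)(\cosh\ell)^{-2}\hat w_j
\]
tangent to $\D$ vanishes. View $Gu_0$ as a set of functions of $(\ell,\theta)$, with $r=e^{-\ell}$. Let $d_j(\ell)$ be the $L^2$ distance from $\hat w_j$ to $Gu_0$ on $[\ell,\ell+2]\times\Sp^1$, divided by the norm of $\hat w_j$ there. By Step 1, $d_j(\ell)\to0$ as $\ell\to\infty$, uniformly in $j$. We claim that $d_j(\ell)\le Ce^{-2\eta\ell}$.

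If not, take indices $j_k$ and numbers $L_k$ with $e^{2\eta L_k}d_{j_k}(L_k)\to\infty$. We omit $j_k$ from the notation. Let $\ell_k$ maximize $d(\ell)e^{-2\eta|\ell-L_k|}$. Then
\[
d(\ell)\le d(\ell_k)e^{2\eta|\ell-\ell_k|},\qquad e^{2\eta\ell_k}d(\ell_k)\to\infty .
\]
Hence $\ell_k\to\infty$ and $e^{-2\ell_k}=o(d(\ell_k))$.

The relative distance between two elements of $Gu_0$ does not depend on $\ell$. For the best approximations at $\ell$ and $\ell+1$ it is at most $C(d(\ell)+d(\ell+1))$. Let $c_k$ be the best approximation at $\ell_k$. Translate $\ell_k$ to $0$ and normalize $c_k$ to $u_0$ by an element of $G$. By \eqref{diff} and its analogue with a small right-hand side, a subsequence of $(\hat w-c_k)/d(\ell_k)$ converges to a Jacobi field $J(\ell,\theta)$ on $\R\times\Sp^1$ with $|J|\le Ce^{2\eta|\ell|}|u_0|$. By \eqref{modes}, $J$ is tangent to $Gu_0$. But on $[0,2]\times\Sp^1$ it is nonzero and orthogonal to that tangent space. This proves the claim.

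Summing a geometric series and using elliptic estimates, we find $c_j\in Gu_0$ with
\begin{equation}\label{decay}
|\nabla^i(\hat w_j-c_j)|\le C_ie^{-2\eta\ell}|c_j|,\qquad i\ge0 .
\end{equation}
The same holds for $w$ with some $c\in Gu_0$, and the uniformity gives $c_j\to c$.

\textbf{Step 3: reduction to finite dimensions.} Give $\Sp^2\setminus w^{-1}\{0\}$ a conformal metric equal to $d\ell^2+d\theta^2$ on each end, and extend $\ell$ smoothly. Let $\mathcal X^i$ be the space of sections $U$ of $w^*T\D$ with $e^{\eta\ell}U/|w|\in H^i$.

Let $\xi\in\R^d$ parametrize, for each zero $p$, a rotation of $\Sp^2$ and an element of $G$, both near the identity. Cutting off their generators gives diffeomorphisms $\Psi_\xi$ of $\Sp^2$ and maps $g_\xi:\Sp^2\to G$ that agree with them near $p$. For small $(\xi,U)\in\R^d\times\mathcal X^3$ put
\[
w_{\xi,U}=\big(g_\xi\,\Pi(w+U)\big)\circ\Psi_\xi^{-1}.
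\]
By \eqref{decay} and the smooth convergence away from the zeros, $w_j=w_{\xi_j,U_j}$ with $(\xi_j,U_j)\to0$.

Take the tangential part of $\Delta_{\Sp^2}w_{\xi,U}+\lambda w_{\xi,U}$ and undo $\Psi_\xi$ and $g_\xi$. Project the result to $w^*T\D$ and multiply by the conformal factor. This defines a map $\mathcal G(\xi,U,\lambda)\in\mathcal X^1$ near $(0,0,\beta(\beta+1))$. It is smooth, because on the ends it is independent of $\xi$, while $H^3\subset C^1_b$ and $H^2$ is an algebra.

The derivative $D_U\mathcal G$ at this point is elliptic, and on each end it converges exponentially to the Jacobi operator of a cylinder. By \cite{LM}, such an operator is Fredholm between exponentially weighted Sobolev spaces if the weight is not an indicial root. This is the case here, since $\alpha+\eta\ne\pm\mu$. Let $P$ be a projection onto the range of the full derivative $D\mathcal G$. By the implicit function theorem, $M=\{P\mathcal G=0\}$ is locally a smooth finite-dimensional manifold. It contains $(\xi_j,U_j,\beta_j(\beta_j+1))$ for large $j$.

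The quotient $\mathcal R=\int|\nabla w_{\xi,U}|^2/\int|w_{\xi,U}|^2$ is a smooth function of $(\xi,U)$. Let $\omega_t$ be the maps along a line through $(\xi_j,U_j)$, with $\omega_0=w_j$. The curve $t\mapsto\omega_t$ is $C^1$ in $L^2$. For $\zeta\in C_c^\infty(0,\infty)$, the map $|x|^{\beta_j}\omega_{t\zeta(|x|)}(x/|x|)$ is a competitor for $v_j$, with energy
\[
\int r^{2\beta_j}\int_{\Sp^2}\Big(|\nabla\omega_{t\zeta}|^2+|\beta_j\omega_{t\zeta}+tr\zeta'\dot\omega_{t\zeta}|^2\Big)\,dr .
\]
Differentiating at $t=0$ and integrating by parts in $r$ gives
\[
\frac d{dt}\Big|_{t=0}\int_{\Sp^2}\big(|\nabla\omega_t|^2-\beta_j(\beta_j+1)|\omega_t|^2\big)=0.
\]
The same computation with $\omega_t=(1+t)w_j$ gives $\mathcal R(\xi_j,U_j)=\beta_j(\beta_j+1)$. Hence $\beta_j(\beta_j+1)$ is a critical value of $\mathcal R|_M$. By Sard's theorem these values form a null set.
\end{proof}

\begin{lemma}\label{gap}
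For each real $\beta\notin\mathcal S$ there is $\eps>0$ with the following property. If $u\in\M_\eps(B_{2r}(x))$, $r\le2$ and $N_u(x,r)\le\beta$, then $N_u(x,r/2)\le\beta$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $u_j$ with $\eps_j\to0$, which we rescale so that $x=0$, $r=1$ and $\|u_j\|_1=1$. A limit $v\in\M_0(B_2)$ satisfies $N_v(0,1/2)\ge\beta\ge N_v(0,1)$. By Lemma \ref{known}(a) it is $\beta$-homogeneous, and its homogeneous extension is a minimizer. So $\beta\in\mathcal S$, a contradiction.
\end{proof}

\section{Regularity near a cylinder}\label{sec:reg}

\begin{definition}
A sequence $u_j\in\M_{\eps_j}(B_{R_j})$ is \emph{cylindrical} if $\eps_j\to0$, $R_j\to\infty$, and $u_j$ converges locally uniformly to a cylinder. We write $Z_j=Z(u_j)$.
\end{definition}

\begin{lemma}\label{flat}
Let $(u_j)$ be cylindrical, and let $y_j\in Z_j$ and $r_j>0$ be bounded sequences. Then $u_j(y_j+r_j\,\cdot)/\|u_j^{y_j}\|_{r_j}$ has a cylindrical subsequence.
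\end{lemma}

\begin{proof}
The points $y_j$ approach the axis, so after a translation we may assume $y_j=0$. Let $\beta>\alpha$ with $\beta\notin\mathcal S$. For large $j$ we have $N_{u_j}(0,r)\le\beta$ on $[1,2]$, and hence on $(0,2]$ by Lemma \ref{gap}. By Proposition \ref{sard}, $\beta$ can be arbitrarily close to $\alpha$. So normalized rescalings at radii tending to zero subconverge to maps $v\in\M_0(\R^3)$ with $v(0)=0$ and $N_v(0,\cdot)\le\alpha$.

Let $D_j(r)$ be the distance in $C(\overline{B_1})$ from $u_j(r\,\cdot)/\|u_j\|_r$ to the set of cylinders with $\|\cdot\|_1=1$. It suffices to show that $\sup_{r\le1}D_j(r)\to0$. If this fails, then for some small $\delta>0$ there are radii $r_j'\to0$ with $D_j(r'_j)=\delta$ along a subsequence. The corresponding limit $v$ is at distance $\delta$ from the cylinders.

For small $\delta$, the director of $v$ is not orientable along a circle, and every disc in $B_1$ spanning this circle contains a zero. So $v$ has uncountably many zeros, and at least two nonisolated ones. At such a zero $z$,
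\[
\alpha\le N_v(z,0^+)\le N_v(z,\infty)\le\alpha,
\]
the last inequality because $\|v^z\|_r=O(r^\alpha)$ as $r\to\infty$. Thus $v$ is $\alpha$-homogeneous about two distinct points, hence invariant along the line through them. Since $v(0)=0$, it is a cylinder by Lemma \ref{known}(b). This is a contradiction.
\end{proof}

Fix $R$. By Lemma \ref{flat}, for large $j$, all $y\in Z_j\cap B_R$ and all $r\le R$, the normalized rescaling of $u_j$ at $(y,r)$ is as close as we wish on $B_{20}$ to a cylinder. Let $L(y,r)$ be the line through $y$ parallel to its axis. The following statements then hold.
\begin{enumerate}[(F1)]
\item $|N_{u_j}(y,r)-\alpha|\le\eta$. Hence, for $r\le1$, we have $\|u_j^y\|_r\le Cr^{\alpha-\eta}$ and, by \eqref{cacc}, $\int_{B_r(y)}|\nabla u_j|^2\le Cr^{1+2\alpha-2\eta}$.
\item At points of $B_{10r}(y)$ farther than $r/100$ from $L(y,r)$, $|u_j|$ is comparable to $\|u_j^y\|_r$. A plane that meets $L(y,r)\cap B_{5r}(y)$ at an angle of at least $\pi/4$ contains a zero within $r/50$ of the intersection point.
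\item If $|\nu|\le r$ and $\nu$ makes an angle of at least $\pi/4$ with $L(y,r)$, then
\[
\|u_j^{y+\nu}-u_j^y\|_r\ge c\,|\nu|\,r^{-1}\|u_j^y\|_r,\qquad c=c(\kappa).
\]
\end{enumerate}
The zero in (F2) is forced by nonorientability. Statement (F3) holds for a cylinder, even if a thin tube around the axis is omitted from the integral on the left. It passes to $u_j$ by $C^1$ convergence outside that tube.

For $p,q\in Z_j$ define
\[
\Theta_j(p,q,r)=\frac{\|u_j^p-u_j^q\|_r}{\|u_j^p\|_r+\|u_j^q\|_r}\le1 .
\]
By \eqref{cacc} and (F1),
\begin{equation}\label{trivial}
\Theta_j(p,q,r)\le C|p-q|/r .
\end{equation}
We will replace $r^{-1}$ by $r^{-\eta}$. The next lemma shows what this implies about $Z_j$. We call $e_3$ vertical.

\begin{lemma}\label{geometry}
Let $(u_j)$ be cylindrical with vertical axis, and let $0\le\delta_j\to0$. Suppose that for each $R$ and large $j$,
\[
\Theta_j(p,q,r)\le C_R\big(|p-q|+\delta_j\big)r^{-\eta}\qquad(p,q\in Z_j\cap B_R,\ 0<r\le1).
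\]
Then for each $R$ and large $j$, the line $L(p,r)$ makes an angle of at most $1/5$ with $e_3$ whenever $p\in Z_j\cap B_R$ and $\delta_j^{1/(2\eta)}\le r\le1$. If $\delta_j=0$, then in $B_R$ the set $Z_j$ is the graph over the axis of a function that is bounded in $C^{1,1-\eta}$, uniformly in $j$.
\end{lemma}

\begin{proof}
Write $u=u_j$. Suppose $p$ and $q=p+r(e_3+m)$ are zeros, where $r\le1/2$, $m$ is horizontal and $|m|\le1/10$. By (F2), the lines $L(p,r)$ and $L(q,r)$ are within an angle $1/8$ of $e_3$. Moreover there is a zero $q'=p+\frac r2(e_3+m')$ with $m'$ horizontal and $|m'-m|\le1/10$.

The vector $\nu=2q'-p-q=r(m'-m)$ is horizontal, and
\[
u^{q+\nu}-u^q=(u^{q'}-u^p)(\,\cdot+q'-p)+(u^{q'}-u^q).
\]
The norms of $u^p$, $u^q$ and $u^{q'}$ at scales $r$ and $2r$ are comparable. So the hypothesis and (F3) give
\begin{equation}\label{midpoint}
|m'-m|\le C(r+\delta_j)r^{-\eta}.
\end{equation}

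Fix a small $r_0$. For $r\in[r_0/2,1]$ the claim follows from the convergence of $u_j$, and there is a zero $q$ as above with $m=o(1)$. Start from any $r\in[r_0/2,r_0]$ and halve $r$ repeatedly. As long as $r\ge\delta_j^{1/(2\eta)}$, the increments \eqref{midpoint} add up to at most $C(r_0^{1-\eta}+\delta_j^{1/2})$. So $|m|\le1/10$ persists, which proves the first assertion.

If $\delta_j=0$, this and (F2) show that $Z_j$ has exactly one point at each height and is the graph of a Lipschitz function $\phi$. Then \eqref{midpoint} reads
\[
|\phi(t+r)-2\phi(t+r/2)+\phi(t)|\le Cr^{2-\eta}\qquad(r\le r_0).
\]
This is the second-difference characterization of $C^{1,1-\eta}$.
\end{proof}

We also need a Liouville theorem. Fix a smooth $\chi$ that equals $1$ on $[0,1/2]$ and $0$ on $[1,\infty)$, and put $\chi_\sigma=\chi(|x'|/\sigma)$.

\begin{lemma}\label{liouville}
Let $J$ be a Jacobi field along $u_0$, defined off the axis, and let $h=r^{1-\alpha}f_{-1}$. Assume that
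\begin{enumerate}[(a)]
\item $\|J\|_\sigma\le C\sigma^{\alpha-\eta}$ for all $\sigma>0$;
\item $h$, and each Fourier coefficient other than $f_{-1}$, is bounded on bounded sets;
\item $\iint\zeta(x_3)\,\partial_r\chi_\sigma\,r^{2\alpha-1}h_r\,dr\,dx_3\to0$ as $\sigma\to0$, for all $\zeta\in C_c^\infty(\R)$.
\end{enumerate}
Then $J=0$.
\end{lemma}

\begin{proof}
Mollify $J$ in $x_3$. Then (b) and (c) hold for all its $x_3$-derivatives, and (a) holds for $\sigma\ge1$. For a coefficient $\varphi$, put $\lambda=\alpha-1$ if $\varphi=f_{-1}$, and $\lambda=\mu$ otherwise. By \eqref{modes}, $H=r^{-\lambda}\varphi$ satisfies
\begin{equation}\label{weighted}
(r^{2\lambda+1}H_r)_r=-r^{2\lambda+1}H_{33}.
\end{equation}
By (b), $r^{2\lambda+1}H_r=b(x_3)+O(r^{2\alpha})$ in the first case, and $r^{2\lambda+1}H_r=b(x_3)+O(r^{\lambda+2})$ in the second. In the first case $b=0$ by (c). In the second, $b\ne0$ would make $|\varphi|$ comparable to $r^{-\lambda}$, contrary to (b).

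Hence $r^{2\lambda+1}H_r\overline H\to0$ as $r\to0$. Testing \eqref{weighted} with $\overline H$ times a squared cutoff therefore produces no term on the axis, and gives $\|\varphi_3\|_R\le CR^{-1}\|\varphi\|_{2R}$. The same applies to $\varphi_3$, so
\[
\int_{B_R}|\varphi_{33}|^2\le CR^{2\alpha-1}\to0\qquad(R\to\infty).
\]
Thus $H_{33}=0$, and then $H_r=0$. So $\varphi=r^\lambda(a+a'x_3)$. By (a), this vanishes unless $\lambda=\alpha-1$ and $a'=0$.

Every mollification of $J$ is therefore of the form $c\cdot\nabla u_0$, and so is $J$. Letting $\sigma\to0$ in (a) gives $J=0$.
\end{proof}

\begin{proposition}\label{lipschitz}
Let $(u_j)$ be cylindrical. For every $R$ there is $C$ such that, for large $j$,
\[
\Theta_j(p,q,r)\le C|p-q|\,r^{-\eta}\qquad(p,q\in Z_j\cap B_R,\ 0<r\le1).
\]
\end{proposition}

\begin{proof}
Put $R_0=R+1$ and $d(p,q)=R_0-\max\{|p|,|q|\}$. For $\tau>0$ define the finite number
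\[
K_j(\tau)=\sup\Big\{\frac{d(p,q)\,r^\eta\,\Theta_j(p,q,r)}{|p-q|+\tau}:\ p,q\in Z_j\cap B_{R_0},\ 0<r\le1\Big\}.
\]
If $\sup_\tau K_j(\tau)$ is bounded for large $j$, we conclude by letting $\tau\to0$. Suppose instead that $K_j=K_j(\tau_j)\to\infty$ along a subsequence. Choose $(p_j,q_j,r_j)$ attaining at least half of $K_j$, and put $\delta_j=\Theta_j(p_j,q_j,r_j)>0$. From now on $R$ denotes an arbitrary large radius.

\textbf{Step 1: blow-up.} By \eqref{trivial}, $r_j^{1-\eta}\le Cd(p_j,q_j)/K_j$. Hence $r_j\to0$ and $r_j/d(p_j,q_j)\to0$. Define
\[
U_j=\frac{u_j(p_j+r_j\,\cdot)}{m_j},\qquad V_j=\frac{u_j(q_j+r_j\,\cdot)}{m_j},\qquad m_j=\|u_j^{p_j}\|_{r_j}+\|u_j^{q_j}\|_{r_j}.
\]
These two maps minimize the same energy.

Let $F,F'\in\{U_j,V_j\}$, possibly equal. Let $a,b\in B_R$ be zeros of $F$ and $F'$, and let $\sigma\le R$. The corresponding points $y,z\in Z_j$ satisfy $|y-z|\le|p_j-q_j|+r_j|a-b|$, and $d(y,z)\ge d(p_j,q_j)/2$ for large $j$. The choice of $(p_j,q_j,r_j)$ gives
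\[
\Theta_j(y,z,r_j\sigma)\le4\delta_j\sigma^{-\eta}\Big(1+\frac{r_j|a-b|}{|p_j-q_j|}\Big).
\]
Since $\delta_jr_j\le C|p_j-q_j|$ by \eqref{trivial}, we obtain
\begin{equation}\label{star}
\|F^a-F'^{\,b}\|_\sigma\le C\big(\delta_j+|a-b|\big)\sigma^{-\eta}\big(\|F^a\|_\sigma+\|F'^{\,b}\|_\sigma\big)
\end{equation}
for $j\ge j(R)$, with $C$ independent of $R$.

By Lemma \ref{flat}, along a subsequence $U_j\to U$ and $V_j\to V$, where each limit is a cylinder or zero, and $\|U\|_1+\|V\|_1=1$. By homogeneity, $\|U-V\|_\sigma/(\|U\|_\sigma+\|V\|_\sigma)$ equals $\delta=\lim\delta_j$ for every $\sigma$. Taking $a=b=0$ in \eqref{star} gives $\delta\le C\delta\sigma^{-\eta}$ for all $\sigma$, so $\delta=0$.

Thus $(U_j)$ and $(V_j)$ are cylindrical with the same limit. We choose coordinates in which its axis is vertical. The limiting equations are $G$-invariant, so we may write the limit as $u_0$. Put
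\[
J_j=(V_j-U_j)/\delta_j,\qquad\|J_j\|_1=1 .
\]
By \eqref{star} and \eqref{diff}, a subsequence converges in $C^1_{\rm loc}$ off the axis to a Jacobi field $J$ that satisfies Lemma \ref{liouville}(a). We will show that $J\ne0$ and that (b) and (c) hold. This contradicts Lemma \ref{liouville}.

\textbf{Step 2: displacement of the zeros.} For $|t|\le R$, choose zeros $a=a_j(t)$ of $U_j$ and $b=b_j(t)$ of $V_j$ at height $t$, measurably in $t$. They exist by (F2), and converge uniformly to $te_3$. For fixed $\sigma$ and large $j$, (F3) and \eqref{star} give
\[
c\,|a-b|\,\sigma^{\alpha-1}\le\|V_j^a-V_j^b\|_\sigma\le\|V_j^a-U_j^a\|_\sigma+\|U_j^a-V_j^b\|_\sigma\le C_{\sigma,R}\,\delta_j+C|a-b|\sigma^{\alpha-\eta}.
\]
For a small fixed $\sigma$ we can absorb the last term. From now on, constants may depend on $R$. With \eqref{star} and (F1) we get
\begin{equation}\label{shift}
|a-b|\le C\delta_j,\qquad\|V_j^b-U_j^a\|_\sigma\le C\delta_j\sigma^{\alpha-2\eta}\quad(0<\sigma\le1).
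\end{equation}

\textbf{Step 3: behavior at the axis.} For fixed $\sigma$ and large $j$, \eqref{shift} and (F1) give
\[
\int_{B_\sigma(a)}|J_j|^2\le C\sigma^{3+2\alpha-4\eta}+C\int_{B_{2\sigma}(b)}|\nabla V_j|^2\le C\sigma^{1+2\alpha-2\eta}.
\]
The set $B_1\cap\{|x'|<\sigma/2\}$ is covered by $C/\sigma$ such balls, so it carries at most $C\sigma^{2\alpha-2\eta}$ of $\int|J_j|^2$. Hence $\|J\|_1=1$.

Fix $t$, and let $c(t)$ be a limit point of $(b-a)/\delta_j$. Along a subsequence, $(V_j^b-U_j^a)/\delta_j$ converges off the axis to the Jacobi field $J^{te_3}+c(t)\cdot\nabla u_0$. By \eqref{shift} and interior estimates,
\[
|J(x',t)+c(t)\cdot\nabla u_0(x')|\le C|x'|^{\alpha-2\eta}\qquad(|x'|\le1/2).
\]
Since $c(t)$ is locally bounded, this proves (b).

\textbf{Step 4: the force from the core is small.} The density $X$ does not depend on $x$. Inner variations therefore show that the stress tensor
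\[
T_{ik}(u)=X\delta_{ik}-\partial_iu\cdot\frac{\partial X}{\partial(\partial_ku)}
\]
is divergence free in the sense of distributions, across the defect set as well. Put $S=(T(V_j)-T(U_j))/\delta_j$. Testing with $\zeta(x_3)\chi_\sigma e_i$, for $i=1,2$ and $\sigma\le1/4$, gives
\begin{equation}\label{balance}
\sum_{k=1}^2\int S_{ik}\,\zeta\,\partial_k\chi_\sigma=-\int S_{i3}\,\zeta'\chi_\sigma .
\end{equation}
We claim that
\begin{equation}\label{core}
\limsup_{j\to\infty}\Big|\int S_{i3}\,\zeta'\chi_\sigma\Big|\le C\sigma^{2\alpha-3\eta}.
\end{equation}
At height $t$, after recentering at $a$ and $b$, the integral $\delta_j\int S_{i3}\chi_\sigma\,dx'$ becomes
\begin{multline*}
\int\big[T_{i3}(V_j)(b+x')-T_{i3}(U_j)(a+x')\big]\chi_\sigma(b+x')\,dx'\\
+\int T_{i3}(U_j)(a+x')\big[\chi_\sigma(b+x')-\chi_\sigma(a+x')\big]\,dx'.
\end{multline*}
In the second integral the bracket is $O(\delta_j/\sigma)$ and is supported in $\sigma/4\le|x'|\le2\sigma$. There $T_{i3}(U_j)\to T_{i3}(u_0)=0$ uniformly. So the second integral is $o(\delta_j)$.

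For the first integral, put $r_*=\delta_j^{1/(2\eta)}$. By \eqref{star} with $F=F'$, Lemma \ref{geometry} applies to both $(U_j)$ and $(V_j)$. Let $r=|x'|\in[r_*,2\sigma]$. The lines $L(a,r)$ and $L(b,r)$ are nearly vertical, so by (F2) both $|U_j^a|$ and $|V_j^b|$ are comparable on $B_{r/4}((x',0))$ to $m=\|U_j^a\|_r$. By \eqref{star} and \eqref{shift}, their difference is at most $C\delta_jr^{-\eta}m\le C\delta_j^{1/2}m$ in the mean.

The potential does not enter $T_{i3}$, which is a quadratic form in the gradient with smooth $0$-homogeneous coefficients. Hence \eqref{diff} and (F1) give
\[
|T_{i3}(V_j)(b+x')-T_{i3}(U_j)(a+x')|\le C\delta_jr^{-\eta}m^2r^{-2}\le C\delta_jr^{2\alpha-3\eta-2}.
\]
The region $|x'|\ge r_*$ thus contributes at most $C\delta_j\sigma^{2\alpha-3\eta}$.

Lemma \ref{geometry} and (F2) also show that $|a_j(t)-a_j(t')|\le Cr_*$ when $|t-t'|\le r_*$, and likewise for $b_j$. So the horizontal discs of radius $r_*$ about these points are covered by $C/r_*$ balls of radius $Cr_*$ centered at zeros. By (F1), after integration in $t$ the region $|x'|<r_*$ contributes at most
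\[
Cr_*^{2\alpha-2\eta}=C\delta_j^{(\alpha-\eta)/\eta}=o(\delta_j).
\]
This proves \eqref{core}.

\textbf{Step 5: the boundary condition.} The left side of \eqref{balance} is supported away from the axis. It converges to the same expression with $S$ replaced by the derivative $T'$ of the Dirichlet stress at $u_0$ in the direction $J$. Only the tangential part $f$ of $J$ enters $T'$.

For a complex function $F$ of $z=x_1+ix_2$, the planar Dirichlet stress satisfies
\[
(Te_r)_1-i(Te_r)_2=-4F_z\overline{F_{\bar z}}\,e^{i\theta}.
\]
Linearizing at $F=z^\alpha$ and integrating over a circle gives
\[
\int_0^{2\pi}\big[(T'e_r)_1-i(T'e_r)_2\big]\,r\,d\theta=-4\alpha\int_0^{2\pi}z^\alpha\overline{f_{\bar z}}\,d\theta=-4\pi\alpha\,r^{2\alpha-1}\overline{h_r}.
\]
So \eqref{balance} and \eqref{core} give (c), which completes the contradiction.
\end{proof}

Since $\gamma<1-\eta$, Proposition \ref{lipschitz}, Lemma \ref{geometry} and interpolation yield the regularity statement.

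\begin{corollary}\label{epsreg}
Let $(u_j)$ be cylindrical. For every $R$ and large $j$, the set $Z_j$ coincides in $B_R$ with the graph of a function $\phi_j$ over the axis, and $\phi_j\to0$ in $C^{1,\gamma}$. The director is not orientable around this graph.
\end{corollary}

\section{A universal doubling bound}\label{sec:univ}

In this section $\kappa_5=\kappa\ge2k_0$, and we assume \eqref{coercive} and $(\operatorname{diam}\Omega)^2\sup|\psi''|\le k_0$. These assumptions are preserved under restriction and rescaling. Constants depend only on $k_0$, and not on $\kappa$.

Inequality \eqref{cacc} holds with such a constant. Variations that decrease $s$ and keep $n$ show that, weakly,
\[
\operatorname{div}\big((I+\kappa^{-1}\kappa_6\,n\otimes n)\nabla s\big)\ge-\kappa^{-1}\sup|\psi''|\,s .
\]
The local maximum principle of De Giorgi and Moser then gives
\begin{equation}\label{moser}
\esssup_{B_{r/2}(x)}s\le C\|s^x\|_r .
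\end{equation}

\begin{lemma}\label{harmonic}
If $u$ is a minimizer with $|u|\le1$ in $B_2$, then there is a harmonic function $h\ge0$ in $B_1$ with $\big\||u|-h\big\|_1\le C\kappa^{-1/8}$.
\end{lemma}

\begin{proof}
\textbf{Step 1: filling loops.} Let $g\in H^1(\Sp^1;\D)$ with $|g|\le1$, and put $e=\int|g'|^2$ and $m=\max|g|$. We claim that $g$ extends to the disc with modulus at most $1$ and Dirichlet energy at most $C(e+\kappa^{-1/2})$.

If $\min|g|\le m/2$, then $m^2\le Ce$, and the extension $rg(\theta)$ works. Otherwise lift the director to a path $n:[0,2\pi]\to\Sp^2$. Then $n(2\pi)=\pm n(0)$ and $\int|n'|^2\le4\kappa e/m^2$.

Interpolate linearly in $\R^3$ between $n$ and a constant path or a half great circle with the same endpoints. Project this homotopy radially to $\Sp^2$ from a suitable center in $B_{1/2}$. Averaging over the center, as in \cite[Section 6]{HL87}, shows that the projected homotopy can be given energy at most $C(\int|n'|^2+1)$. It fixes the endpoints, so it defines a map from an annulus to $\mathbf{RP}^2$.

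On this annulus, interpolate the modulus linearly from $|g|$ to $m$. The resulting energy is at most $C(e+1/\kappa)$. Fill the inner disc with a constant or with the cross-section of a cylinder, which has energy $2\pi\alpha m^2\le\pi\kappa^{-1/2}$. This proves the claim.

\textbf{Step 2: a boundary layer.} By \eqref{cacc}, there is $t\in(1,3/2)$ with $\int_{\partial B_t}|\nabla u|^2\le C$. Let $h$ be the harmonic extension of $|u|$ from $\partial B_t$, and fix $n_*\in\Sp^2$. Put $\delta=\kappa^{-1/4}/2$. We join $u$ to $u_*=\kappa^{-1/2}|u|\Phi(n_*)$ across $\partial B_t\times[0,\delta]$ by Luckhaus's construction \cite{Lu}.

Divide the sphere into at most $C\delta^{-2}$ cells, uniformly bi-Lipschitz to squares of side $\delta$, such that the energy of $u$ on the edges is at most $C/\delta$. Above each vertex, keep the modulus fixed and move the director to $n_*$ along a geodesic. This costs at most $C/(\kappa\delta)$.

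Fill the face above each edge by Step 1, at cost at most $C(\delta\int_{\rm edge}|\nabla u|^2+\kappa^{-1/2})$. Then extend $0$-homogeneously into each three-dimensional cell, which multiplies the energy on its boundary by at most $C\delta$. The layer has total energy at most
\[
C(\delta+\delta^{-1}\kappa^{-1/2})\le C\kappa^{-1/4}.
\]

Place this layer in $B_t\setminus B_{t-\delta}$. In $B_{t-\delta}$ use the director $n_*$, and take the modulus to be a rescaled copy of $h$. The terms with $\kappa_6$ and $\psi$ are $O(1/\kappa)$ for $u$ and for this inner map. Minimality gives
\[
\int_{B_t}\big|\nabla(|u|-h)\big|^2=\int_{B_t}\big|\nabla|u|\big|^2-\int_{B_t}|\nabla h|^2\le C\kappa^{-1/4}.
\]
Poincar\'e's inequality finishes the proof.
\end{proof}

\begin{proposition}\label{harnack}
If $\kappa$ is sufficiently large in terms of $k_0$, then every minimizer satisfies
\[
\esssup_{B_{3r/2}(x)}s\le C\|s^x\|_r\qquad\text{whenever }\overline{B_{2r}(x)}\subset\Omega .
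\]
\end{proposition}

\begin{proof}
Rescale so that $B_{2r}(x)=B_1$, and put $d(y)=1-|y|$. For an exponent $p$ to be chosen, let $M=\esssup_{B_1}d^ps$. We may assume $M>0$. Take a Lebesgue point $x_0$ with $d(x_0)^ps(x_0)\ge M/2$, and put $\sigma=d(x_0)/4$. Then $s\le2^{p+1}s(x_0)$ on $B_{2\sigma}(x_0)$.

Lemma \ref{harmonic} gives a harmonic function $h\ge0$ in $B_\sigma(x_0)$ with
\[
\|(s-h)^{x_0}\|_\sigma\le C2^p\kappa^{-1/8}s(x_0).
\]
By \eqref{moser}, $\|s^{x_0}\|_{\sigma/2}\ge cs(x_0)$. Suppose $\kappa$ is large in terms of $p$. Harnack's inequality then gives $h\ge cs(x_0)$ on $B_{3\sigma/4}(x_0)$. So the mean of $s$ over any ball of radius $\sigma/4$ inside $B_{3\sigma/4}(x_0)$ is at least $c's(x_0)$, with $c'$ independent of $p$.

If $|x_0|\ge\sigma$, take the ball centered at $x_0-\sigma x_0/(2|x_0|)$. On it $d\ge\frac{17}{16}d(x_0)$, so $M\ge(17/16)^pc'M/2$. We fix $p$ so large that this is false.

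Therefore $|x_0|<\sigma$. It follows that $1/5<\sigma\le1/4$ and $B_\sigma(x_0)\subset B_{1/2}$. Hence
\[
\esssup_{B_{3/4}}s\le4^pM\le2\cdot4^ps(x_0)\le C\|s\|_{1/2}.\qedhere
\]
\end{proof}

In particular, a nontrivial minimizer in a connected domain vanishes on no ball.

\section{Proof of the Main Results}\label{sec:final}

Define the \emph{regularity scale} $\varrho(y)$ as the supremum of the radii $r\le1$ with the following property, and as $0$ if there are none. Either $Z\cap B_r(y)$ is empty, or it equals $\Gamma\cap B_r(y)$, where $\Gamma$ is the graph over a line of a function $\phi$ with $\sup|\phi'|+r^\gamma[\phi']_\gamma\le1/10$, and the director is not orientable around $\Gamma$.

\begin{lemma}\label{annulus}
For every $\beta$ there is $c\in(0,1/10)$ with the following property. Let $u\in\M_c(B_{8r}(x))$ with $r\le1/2$, and suppose that
\[
N_u(x,4r)\le\beta,\qquad N_u(x,2r)\ge N_u(x,4r)-c .
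\]
Then $\varrho(y)\ge cr$ whenever $r\le|y-x|\le2r$. If moreover $y\in Z$, then the tangent to $Z$ at $y$ makes an angle less than $\pi/4$ with $y-x$.
\end{lemma}

\begin{proof}
Take counterexamples $u_j,y_j$ with $c_j\to0$, rescaled so that $x=0$, $r=1$ and $\|u_j\|_4=1$. Along a subsequence $y_j\to y\ne0$ and $u_j\to v\in\M_0(B_8)$, with $N_v(0,2)\ge N_v(0,4)$. So $v$ is homogeneous.

If $v(y)\ne0$, then $u_j$ has no zeros in a fixed ball about $y$, a contradiction. If $v(y)=0$, then $v$ has a tangent cylinder at $y$ with axis $\R y$. Choose $\sigma_j\to0$ so slowly that $\sigma_j\ge c_j$ and the normalized maps $u_j(y_j+\sigma_j\,\cdot)$ form a cylindrical sequence with this axis. Corollary \ref{epsreg} now gives both conclusions for large $j$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Step 1: there are few bad scales.} Continuity follows from Lemma \ref{compact}. By \eqref{dbl}, there is $\beta=\beta(\kappa,\Lambda)\notin\mathcal S$ with $N_u(x,2)\le\beta$ for all $x\in\overline{B_1}$. Let $c$ be as in Lemma \ref{annulus}. By Proposition \ref{sard} we can choose
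\[
-2=\beta_0<\beta_1<\dots<\beta_m=\beta,\qquad\beta_l\notin\mathcal S,\quad\beta_l-\beta_{l-1}<c .
\]
Take $\eps\le c$ so small that Lemma \ref{gap} applies to each $\beta_l$. Then the index $l$ with $N_u(x,2^{1-i})\in(\beta_{l-1},\beta_l]$ is a nonincreasing function of $i\ge0$.

Consider the annuli $\{2^{-i-1}<|y-x|\le2^{-i}\}$, $i\ge-1$. Call an annulus \emph{good} if $i\ge0$ and the index is the same for $i$ and $i+1$. At most $m$ annuli about $x$ are not good. Lemma \ref{annulus} applies on each good one, so there
\begin{equation}\label{good}
\varrho(y)\ge c|y-x|/2 .
\end{equation}

\textbf{Step 2: counting.} Let $E\subset\overline{B_1}\cap\{\varrho<t\}$ be a finite set whose points are at least $2t/c$ apart. By \eqref{good}, for each $x\in E$ the other points of $E$ lie in at most $m$ of the annuli about $x$.

Any set with this last property has at most $C_0^m$ points, for an absolute constant $C_0$. To see this, split $E$ into $C_0$ pieces of diameter less than $\frac14\operatorname{diam}E$. For each $x\in E$, the annulus that contains a point of $E$ farthest from $x$ contains no point of the piece of $x$. So each piece has the property with $m-1$ in place of $m$, and we conclude by induction.

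Consequently, for every $t>0$, the set $\overline{B_1}\cap\{\varrho<t\}$ is covered by $C_0^m$ balls of radius $2t/c$. Also, $\varrho$ vanishes at no more than $C_0^m$ points of $\overline{B_1}$. This proves (ii).

\textbf{Step 3: length.} For $0<\sigma\le1$, Step 2 shows that $Z\cap B_1\cap\{\sigma\le\varrho<2\sigma\}$ is covered by $C$ balls of radius $\sigma/4$ centered in this set. In each ball, $Z$ lies in a graph of slope at most $1/10$. So this part of $Z$ has length at most $C\sigma$. For $t\le\sigma$, its $t$-neighborhood has volume at most $C\sigma t^2$. The $t$-neighborhood of $B_1\cap\{\varrho<t\}$ has volume at most $Ct^3$. Summing over dyadic $\sigma$ proves (i).

\textbf{Step 4: the arcs.} Let $b\in Z\cap B_1$. All sufficiently small annuli about $b$ are good. For small $r$, the set $Z\cap\overline{B_r(b)}\setminus\{b\}$ is therefore a relatively closed $C^{1,\gamma}$ curve whose tangent is within $\pi/4$ of the radial direction. The function $|y-b|$ is strictly monotone on each component. So each component is an arc from $\partial B_r(b)$ to $b$, and is $\sqrt2$-Lipschitz in this parameter.

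By \eqref{good}, near a point $y\in Z\cap\partial B_t(b)$ the set $Z$ is a single graph in $B_{ct/2}(y)$, which meets $\partial B_t(b)$ only at $y$. This gives the separation and the bound on the number of arcs. Finally, the director is not orientable around any of the points of $Z\cap\partial B_t(b)$. Small loops about all these points together bound the rest of the sphere, so their number is even.
\end{proof}

\begin{proof}[Proof of Theorem \ref{universal}]
For small $\eps$, the assumptions of Section \ref{sec:univ} hold in $B_{10}$ with $k_0=2$, and with $\kappa_5$ in the role of $\kappa$. For large $\kappa_*$, four applications of Proposition \ref{harnack} give \eqref{dbl} with an absolute constant $\Lambda$. Now apply Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dimension}]
We work in small balls, where the assumption on $\psi$ in Section \ref{sec:univ} holds. Let $m(r)=\fint_{B_r(x)}s$. Proposition \ref{harnack}, together with $\|s^x\|_r^2\le m(r)\esssup_{B_r(x)}s$, gives $m(r)>0$ and $\esssup_{B_{2r}(x)}s\le Cm(r)$. By Lemma \ref{harmonic} and the mean value property,
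\[
|m(r/2)-m(r)|\le C\kappa^{-1/8}m(r).
\]
Hence $m(r)\ge c(x)r^\omega$ for small $r$, with $\omega=C\kappa^{-1/8}$.

Suppose that $\int_{B_r(x)}|\nabla s|^2\le r^{1+4\omega}$ for all small $r$. Poincar\'e's inequality then gives $|m(r/2)/m(r)-1|\le C(x)r^\omega$. This is summable over dyadic $r$, so $\liminf_{r\to0}m(r)>0$.

Every point of the set in the theorem therefore satisfies
\[
\limsup_{r\to0}r^{-1-4\omega}\int_{B_r(x)}|\nabla s|^2\ge1.
\]
By the Vitali covering lemma, such points form a set of locally finite $\mathcal H^{1+4\omega}$ measure.
\end{proof}

\begin{remark}
For every $\kappa>1$, boundary data can take the place of \eqref{dbl}. Let $\Omega$ be a bounded connected Lipschitz domain, let $g\in H^1(\Omega;\D)$ have nonzero trace, and let $K\subset\Omega$ be compact. Minimizers in $\M_{\eps_j}(\Omega)$ with this trace, where $\eps_j\to0$, subconverge to a nontrivial map in $\M_0(\Omega)$, which vanishes on no ball. They therefore satisfy \eqref{dbl}, rescaled and with a fixed $\Lambda$, on finitely many balls that cover $K$. So there is $\eps=\eps(\kappa,\gamma,g,K,\Omega)>0$ such that the conclusions of Theorem \ref{main} hold near $K$ for all minimizers in $\M_\eps(\Omega)$ with this trace.
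\end{remark}

\end{document}
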